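\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{coro}[theo]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Equivariant Dirac operators and an effective Jordan theorem for the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
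\maketitle

{\small\tableofcontents}

\section{Introduction}

A group which preserves an elliptic operator of non-zero index cannot act in an arbitrary way. For a compact connected group and a $\mathrm{Spin}^c$ Dirac operator, Paradan and Vergne \cite{PV} showed that a non-zero index constrains the generic stabilizer, and they located the invariant part of the index by means of a moment map. For a finite group there is no moment map, and the generic stabilizer of an effective action is trivial. We show that the index then controls the size of the {\bf smallest orbit}, and hence how far the group is from being abelian.

The case of greatest interest is the Dolbeault operator of a rationally connected variety, whose index is $1$. Every finite subgroup of the Cremona group $\Bir(\Pbb^n)$ preserves such an operator. Serre \cite{Se} asked whether these subgroups satisfy Jordan's theorem, as finite subgroups of $GL_n(\C)$ do. Our main result is the following.

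\begin{theo}\label{theo:main}
There is an absolute, effectively computable constant $c$ with the following property. Let $X$ be a rationally connected complex variety of dimension $n\geq 1$, and let $G\subset\Bir(X)$ be a finite group.

$\bullet$ The group $G$ has a normal abelian subgroup of index at most $\exp(cn^6)$.

$\bullet$ If $X$ and the elements of $G$ are defined over $\Q$, then $|G|\leq\exp(cn^6)$.
\end{theo}

The optimal bound for the index is at least $2^nn!$ (see Section \ref{sec:examples}). So its logarithm lies between two powers of $n$.

Here is what was known. Serre treated $n=2$. Prokhorov and Shramov \cite{PS1,PS2} used the equivariant minimal model program to reduce the existence of both bounds to the boundedness of terminal Fano varieties, which was then proved by Birkar \cite{Bi}. That argument does not produce a number. Explicit constants were found for $n=3$ \cite{PS3}, and we are not aware of any for $n\geq4$.

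Our proof uses {\bf neither the minimal model program nor the boundedness of Fano varieties}. It rests on resolution of singularities, the Kawamata--Viehweg vanishing theorem and the Atiyah--Segal fixed point formula. The classification of finite simple groups affects only the size of the bound (Remark \ref{rem:cfsg}).

\subsection{Description of the results}

Theorem \ref{theo:main} combines a differentiable statement and an algebraic one. For a prime $p$, put
$$
c_p(m)=\sum_{j=1}^m j\Big\lfloor\frac{j}{p-1}\Big\rfloor .
$$
This number is at most $m^3/(p-1)$, and it is zero when $p>m+1$.

\begin{theo}\label{theo:orbit}
Let a finite $p$-group $P$ act smoothly on a closed manifold $M$ of dimension at most $m$. Suppose that $P$ preserves an elliptic operator whose index is non-zero, of $p$-adic valuation $v$. Then $P$ has an orbit of cardinality at most $p^{(m+1)v+c_p(m)}$.
\end{theo}

The group need not be abelian, and the Betti numbers of $M$ do not appear. For abelian groups, results of this kind go back to Conner--Floyd \cite{CF} and Browder \cite{Br}. In algebraic geometry, Haution \cite{Ha} obtained fixed points when $p$ is large compared with the dimension, and Xu \cite{Xu} applied this to $p$-subgroups of Cremona groups. Koll\'ar and Zhuang \cite{KZ} gave sharp bounds for abelian groups.

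\begin{theo}\label{theo:tower}
Let $X$ and $G$ be as in Theorem \ref{theo:main}, with $X$ and the elements of $G$ defined over a subfield $k\subset\C$. There are normal subgroups
$$
1=G_0\subset G_1\subset\cdots\subset G_n=G
$$
such that each $G_i/G_{i-1}$ has a faithful complex representation of dimension at most $(2n)^{2n}$, whose character is $G$-invariant and takes its values in $k$.
\end{theo}

The differentiable side has two further applications. Ghys asked whether Jordan's theorem holds in the diffeomorphism group of a closed manifold. It fails for $T^2\times S^2$ \cite{CPS1}, and Mundet i Riera \cite{Mu} proved it when the Euler characteristic is non-zero. Theorem \ref{theo:orbit}, together with \cite{CPS2}, settles the case of the other rational characteristic numbers.

\begin{theo}\label{theo:diff}
Let $M$ be a closed connected oriented manifold with a non-zero Pontryagin number. Every finite group of diffeomorphisms of $M$ has an abelian subgroup whose index is bounded in terms of $M$.
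\end{theo}

In his ``prize question'' \cite{HBJ}, Hirzebruch asked for a closed spin $24$-manifold with $p_1=0$, $\widehat A(M)=1$ and $\widehat A(M,\T_\C M)=0$. The twisted Dirac indices which form its Witten genus are the coefficients of $j-744$. He hoped that the Monster would act on it, which would account for moonshine. Mahowald and Hopkins \cite{MH} proved that such manifolds exist. We show that no connected one carries the action.

\begin{theo}\label{theo:monster}
If the Monster acts smoothly and non-trivially on a closed connected spin manifold $M$ of dimension $24$, then
$$
\widehat A(M,\T_\C M)\equiv 24\,\widehat A(M)\pmod{13}.
$$
In particular one cannot have $\widehat A(M)=1$ and $\widehat A(M,\T_\C M)=0$.
\end{theo}

\subsection{Strategy}

We take from \cite{PV} a point of view: a multiplicity in the equivariant index is compared with the contributions of fixed point sets. For a $p$-group, we construct a subgroup and a linear character of it whose multiplicity, being an integer, forces some fixed point set to carry an elliptic operator with index of small valuation. Theorem \ref{theo:orbit} follows by induction on the dimension.

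For Theorem \ref{theo:tower}, we start with any invariant birational linear system and replace it repeatedly by its adjoint. As long as the Seshadri constant at a generic point is large, the adjoint system is again birational. On a uniruled variety the process must stop: this is Castelnuovo's termination of adjunction. When it stops, there are curves of small degree relative to their multiplicity, and chains of these curves define a canonical fibration. Sections on a fibre are counted by differentiating families of divisors. This last technique is due to Nadel \cite{Na}, Campana \cite{Ca} and Ein--K\"uchle--Lazarsfeld \cite{EKL}, and fibrations attached to small Seshadri constants were studied by Hwang and Keum \cite{HK}. The point here is that only the fibres need to be bounded, since the base is handled by induction.

Group theory then gives a nilpotent subgroup of small index. The passage from nilpotent to abelian is made by the Dolbeault operator.

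\subsection{Outline of the article}

$\bullet$ Section \ref{sec:index} contains the proof of Theorem \ref{theo:orbit}.

$\bullet$ In Section \ref{sec:fibration} we construct the invariant fibration and prove Theorem \ref{theo:tower}.

$\bullet$ In Section \ref{sec:jordan} we deduce Theorem \ref{theo:main}.

$\bullet$ Section \ref{sec:pontryagin} is devoted to Theorems \ref{theo:diff} and \ref{theo:monster}.

$\bullet$ Section \ref{sec:examples} gives examples, and lower bounds for essential dimension.

\begin{center}\bf Notations\end{center}

\begin{itemize}
\item $v_p$ is an extension to $\overline\Q$ of the $p$-adic valuation, with $v_p(p)=1$. If $\zeta\neq1$ is a root of unity of $p$-power order, then $0<v_p(1-\zeta)\leq 1/(p-1)$.
\item An invariant elliptic operator on a closed $P$-manifold $M$ is identified with its symbol class $a\in\K_P(\T^*M)$. The character of its equivariant index is $\chi_a$, and $\ind(a)=\chi_a(1)$. Components of $M$ may have different dimensions.
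\item $M^g$ is the fixed point set of $g$. Centralizers and normalizers are written $C_G(\cdot)$ and $N_G(\cdot)$.
\item Varieties are geometrically integral. The properties ``uniruled'' and ``rationally connected'' refer to a smooth projective model over $\C$.
\item Constants implied by $O(\cdot)$ are absolute and effective.
\end{itemize}

\section{The index and the smallest orbit}\label{sec:index}

\subsection{The contribution of a fixed point set}

Let $P$ be a finite $p$-group acting on a closed manifold $M$ of dimension at most $m$, and let $a\in\K_P(\T^*M)$.

\begin{lem}\label{lem:local}
Let $g$ be a central element of a subgroup $C\subset P$, with $\chi_a(g)\neq0$. There exists $b\in\K_C(\T^*M^g)$ such that
$$
v_p(\ind(b))\leq v_p(\chi_a(g))+\frac{m}{p-1}.
$$
\end{lem}

\begin{proof}
Decompose the complexified normal bundle of $M^g$ as $\bigoplus_{\zeta\neq1}N_\zeta$, and the restriction of $a$ to $\T^*M^g$ as $\sum_\eta a_\eta$, according to the eigenvalues of $g$. Both decompositions are $C$-equivariant. The Atiyah--Segal formula \cite{AS} reads
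$$
\chi_a(g)=\ind\left(\frac{\sum_\eta\eta\,a_\eta}{\prod_\zeta\sum_i(-\zeta)^i\bigwedge^iN_\zeta}\right),
$$
where the ordinary index on $M^g$ is extended by $\C$-linearity.

Cut $M^g$ into $C$-invariant open pieces on which the dimension $f$ and the ranks $r_\zeta=\rk N_\zeta$ are constant. If $N_\zeta$ is written formally as a sum of line bundles $L_i$, the inverse of the corresponding factor is
$$
\prod_i(1-\zeta L_i)^{-1}=\sum_{j\geq0}\frac{\zeta^j}{(1-\zeta)^{r_\zeta+j}}\,h_{\zeta,j},
$$
where $h_{\zeta,j}$ is the complete symmetric polynomial of degree $j$ in the $L_i-1$. It is an integral polynomial in the exterior powers of $N_\zeta$, so it is a $C$-equivariant class. Its Chern character starts in degree $2j$. Hence the class $a_\eta\prod_\zeta h_{\zeta,j_\zeta}$ has index zero unless $\sum j_\zeta\leq f/2$, and in that case $\sum(r_\zeta+j_\zeta)\leq m$.

Thus $\chi_a(g)$ is a finite sum of terms $\xi\cdot\ind(b)$, with $b\in\K_C(\T^*M^g)$ and $v_p(\xi)\geq-m/(p-1)$. One of them has valuation at most $v_p(\chi_a(g))$.
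\end{proof}

\subsection{Proof of Theorem \ref{theo:orbit}}

We prove the statement for every class $a$ with $v=v_p(\ind(a))<\infty$, by induction on $m$ and then on $|P|$. Two reductions are available.

$\bullet$ If $a$ is a sum of classes, we may replace it by a summand whose index has the least valuation.

$\bullet$ Suppose that $\ind(a)=[P:H]\ind(a')$, where $H$ has index $p^h>1$ and $a'$ is an $H$-equivariant class on a union of components of $M$. By induction $H$ has an orbit of cardinality at most $p^{(m+1)(v-h)+c_p(m)}$. The $P$-orbit containing it is at most $p^h$ times larger, and we are done.

Applying this to the components of $M$, we may assume that $M$ is connected. If $M$ is a point there is nothing to prove, so we assume $\dim M=m\geq1$.

\medskip

{\em The kernel.} Let $K$ be the kernel of the action on $M$. Let $A\subset K$ be maximal among the abelian subgroups of $K$ that are normal in $P$. The class $a$ splits according to the $P$-orbits of characters of $A$, and the summand attached to the orbit of $\lambda$ is induced from the stabilizer of $\lambda$. So we may assume that $A$ acts on the bundles defining $a$ through one $P$-invariant character $\lambda$.

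If $\ker\lambda\neq1$, we replace $P$ by $P/\ker\lambda$ and use induction. So we assume that $\lambda$ is faithful. Being invariant, it forces $A$ to be central in $P$. It follows that $A=K$. Otherwise $K/A$ would contain a central subgroup of $P/A$ of order $p$, whose preimage would be abelian and normal.

\medskip

{\em A chain of characters.} We construct subgroups $K\subset Z_i\lhd P_i\subset P$ and $P_i$-invariant linear characters $\lambda_i$ of $Z_i$ extending $\lambda$, with
$$
[Z_i:K]=p^i,\qquad [P:P_i]\leq p^i .
$$
Start with $(Z_0,P_0,\lambda_0)=(K,P,\lambda)$. If $Z_i\neq P_i$, choose a central subgroup $Z_{i+1}/Z_i$ of order $p$ in $P_i/Z_i$. The group $Z_{i+1}/\ker\lambda_i$ is a cyclic extension of a central subgroup, so it is abelian. Hence $\lambda_i$ has $p$ extensions to $Z_{i+1}$. Let $\lambda_{i+1}$ be one of them, and let $P_{i+1}$ be its stabilizer in $P_i$, which has index $1$ or $p$.

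The construction stops at an index $t$ with $Z_t=P_t$, and then $|P/K|\leq p^{2t}$. If $t\leq v$, every orbit has at most $p^{2v}$ points and we are done. Assume that $t>v$, and consider
$$
S_i=\sum_{g\in Z_i/K}\chi_a(g)\lambda_i(g)^{-1}=p^i\mu_i .
$$
Here $\mu_i\in\Z$ is the multiplicity of $\lambda_i$ in the equivariant index. We have $S_0=\ind(a)$ and $v_p(S_{v+1})>v$. Let $i\leq v$ be the first index such that $v_p(S_{i+1})>v$.

If $P_{i+1}\neq P_i$, the $p$ extensions of $\lambda_i$ are conjugate. Then $\mu_i=p\mu_{i+1}$ and $S_{i+1}=S_i$, against the choice of $i$. Therefore $P_{i+1}=P_i$.

\medskip

{\em Descent to a fixed point set.} The integer $S_{i+1}-S_0$ has valuation $v$. Group its terms by $P_i$-conjugacy classes in $Z_{i+1}/K$. Since $\lambda_{i+1}$ is $P_i$-invariant and faithful on $K$, an element of $P_i$ which centralizes $g\in Z_{i+1}$ modulo $K$ centralizes $g$. So there is $g\in Z_{i+1}\setminus K$ such that
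$$
h+v_p(\chi_a(g))\leq v,\qquad\text{where } C=C_{P_i}(g)\text{ and } p^h=[P_i:C].
$$
Lemma \ref{lem:local} gives $b\in\K_C(\T^*M^g)$ with $v_p(\ind(b))\leq v-h+\lfloor m/(p-1)\rfloor$.

As $M$ is connected and $g\notin K$, we have $\dim M^g\leq m-1$. We apply the induction hypothesis to $(C,M^g,b)$. Since $[P:C]\leq p^{v+h}$, we obtain a $P$-orbit of cardinality $p^e$ with
$$
e\leq v+h+m\Big(v-h+\Big\lfloor\frac m{p-1}\Big\rfloor\Big)+c_p(m-1)\leq(m+1)v+c_p(m).
$$
This proves the theorem. \hfill$\Box$

\subsection{Nilpotent groups}

\begin{coro}\label{coro:nilpotent}
Let a finite nilpotent group act effectively on a closed connected manifold of dimension $m$, preserving an elliptic operator of index $I\neq0$. Then it has an abelian subgroup of index at most $m!\,2^{m^4}|I|^{m+1}$.
\end{coro}

\begin{proof}
The group is the product of its Sylow subgroups. In the Sylow $p$-subgroup, take the stabilizer of a point of the orbit given by Theorem \ref{theo:orbit}. It acts faithfully on the tangent space. Complex representations of $p$-groups are monomial, so this stabilizer has an abelian subgroup whose index is a power of $p$ dividing $m!$. The product of these abelian subgroups has index at most
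$$
m!\,|I|^{m+1}\prod_{p\leq m+1}p^{c_p(m)}.
$$
The last product has at most $m$ factors, each at most $p^{m^3/(p-1)}\leq2^{m^3}$.
\end{proof}

\section{An invariant fibration}\label{sec:fibration}

In this section $k\subset\C$ is a countable field, $X$ is a uniruled variety of dimension $n\geq1$ over $k$, and $G$ is a finite group of birational maps of $X$ defined over $k$. We prove the following result.

\begin{prop}\label{prop:fibration}
There is a $G$-stable field $k\subset\mathcal K\subset k(X)$, of transcendence degree less than $n$, such that the kernel $Q$ of the action of $G$ on $\mathcal K$ acts on a graded integral $\C$-algebra $R=\bigoplus_{\ell\geq0}R_\ell$ with these properties:
\begin{itemize}
\item[a)] $R_0=\C$ and $\dim R_\ell\leq(4n^2\ell)^n$ for $\ell\geq1$;
\item[b)] $Q$ acts faithfully on $R_1$;
\item[c)] the character of $R_1$ is $G$-invariant and takes its values in $k$.
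\end{itemize}
\end{prop}

\subsection{Generic points and short curves}

Let $X^\circ$ be the set of complex points of $X$ which lie on no proper closed subset defined over $k$. It is the set of $k$-embeddings $k(X)\to\C$, so it does not depend on the birational model. The group $G$ acts freely on $X^\circ$. The group $\Gamma=\Aut(\C/k)$ acts transitively on it, and so does $\Aut(\C/\bar k)$, because $X$ is geometrically integral.

\begin{defi}
$\bullet$ A {\em model} is a smooth projective birational model of $X$ over $k$, on which $G$ acts regularly, together with a $G$-linearized globally generated line bundle $L$ whose sections separate the points of $X^\circ$.

$\bullet$ An irreducible curve $C$ through $x\in X^\circ$ is {\em short at $x$} if it is defined over the algebraic closure of $k(x)$ and
$$
L\cdot C\leq(2n+1)\mult_xC .
$$
\end{defi}

Models exist by equivariant resolution of singularities. The bundle $L$ is nef and big. The pairs $(x,C)$ with $C$ short at $x$ are permuted by $G$ and by $\Gamma$.

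\begin{lem}[Termination of adjunction]\label{lem:adjunction}
There is a model with a short curve at every point of $X^\circ$.
\end{lem}

\begin{proof}
Among all models $(X,L)$, and all rational curves $C_0\subset X$ meeting $X^\circ$, choose those for which the non-negative integer $L\cdot C_0$ is least. Rational curves through a very general point are free \cite[II.3.11]{Ko}. By $\Gamma$-conjugation this holds at each point of $X^\circ$. So $K_X\cdot C_0\leq-2$.

Suppose that this model has no short curve at some, hence at every, point $x\in X^\circ$. On the blow-up of $x$, with exceptional divisor $E_x$, the class $L-(2n+1)E_x$ is then nef over $\overline{k(x)}$, and therefore over $\C$. On the blow-up $\widetilde X$ of two distinct points $x,y\in X^\circ$, the class
$$
L-n(E_x+E_y)=\frac{n\big(L-(2n+1)E_x\big)+n\big(L-(2n+1)E_y\big)+L}{2n+1}
$$
is nef and big. We have $K_{\widetilde X}=K_X+(n-1)(E_x+E_y)$, so the Kawamata--Viehweg theorem \cite[4.3.1]{La} gives
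$$
H^1(\widetilde X,K_X+L-E_x-E_y)=0 .
$$
Thus the sections of $K_X+L$ separate the points of $X^\circ$.

Resolve the base ideal of $|K_X+L|$ equivariantly by $\pi:X'\to X$. Write $\pi^*(K_X+L)=L'+B$, where $B$ is the fixed divisor. Then $(X',L')$ is a model. The strict transform $C_0'$ of $C_0$ is not contained in $B$, since $B$ is defined over $k$. Hence
$$
L'\cdot C'_0\leq(K_X+L)\cdot C_0\leq L\cdot C_0-2,
$$
which contradicts our choice.
\end{proof}

From now on we work on such a model.

\subsection{The fibres}

We say that a closed subset $Z\subset X_\C$ is {\em saturated} if it contains every short curve at every point of $Z\cap X^\circ$. An intersection of saturated sets is saturated. So each $x\in X^\circ$ lies in a smallest saturated set $F_x$, which has positive dimension. We have $F_{\sigma x}=\sigma F_x$ for $\sigma$ in $\Gamma$ or in $G$.

\begin{lem}\label{lem:fibre}
Let $x\in X^\circ$ and $F=F_x$. Let $k_F$ be the smallest field containing $k$ over which $F$ is defined.

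$\bullet$ There are irreducible closed sets $\{x\}=Z_0\subsetneq Z_1\subsetneq\cdots\subsetneq Z_t=F$ such that $Z_{i+1}$ is the closure of a union of short curves at points of $Z_i\cap X^\circ$.

$\bullet$ We have $k_F\subset k(x)$, and $F\cap X^\circ$ is the set of points of $F$ which are generic over $k_F$.
\end{lem}

\begin{proof}
Suppose that $Z_i\subset F$ has been constructed. If it is saturated, it equals $F$. Otherwise there is a curve $C\not\subset Z_i$ which is short at some $y\in Z_i\cap X^\circ$. It is defined over a finite extension of $k(y)$. So it is a member $C_{u_0}$ of a flat family $(C_u)_{u\in U}$ of geometrically integral curves, where $U$ is an integral $k$-scheme, \'etale over $X$, and $u_0$ lies over $y$. Any $u\in U(\C)$ lying over $X^\circ$ is $\Gamma$-conjugate to $u_0$. For such $u$, the curve $C_u$ is short at the image of $u$.

Let $W$ be an irreducible component through $u_0$ of the preimage of $Z_i$ in $U_\C$. It dominates $Z_i$. Its points lying over $X^\circ$ are dense in it, because they form the complement of countably many proper closed subsets. Define $Z_{i+1}$ as the closure of $\bigcup_{u\in W}C_u$. It is irreducible, it contains $Z_i$ and $C$, and the short curves of the family are dense in it. In particular $Z_{i+1}\subset F$. The dimension increases at each step, which proves the first point.

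An element of $\Gamma$ preserves $F$ exactly when it fixes $k_F$ pointwise. Those fixing $x$ preserve $F$, so $k_F\subset k(x)$. Now let $y=\sigma x$ belong to $F\cap X^\circ$. Then $\sigma F=F_y\subset F$, and equality holds for reasons of dimension. So all points of $F\cap X^\circ$ are conjugate over $k_F$. Finally, a point of $F$ generic over $k_F$ specializes to $x$, so it belongs to $X^\circ$. The second point follows.
\end{proof}

\subsection{Sections on a fibre}

Fix $F=F_x$ and $\ell\geq1$, and put $V=H^0(F,L^{\otimes\ell})$. The variety $F$ is smooth at each $y\in F\cap X^\circ$. We write $V(y,j)$ for the space of sections which vanish at $y$ to order greater than $j$. The next lemma is a version of the differentiation argument of \cite{Na,EKL}.

\begin{lem}\label{lem:differentiation}
Let $y\in F\cap X^\circ$. If $V(x,j)\subset V(y,0)$, then $V(x,j+i)\subset V(y,i)$ for all $i\geq0$.
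\end{lem}

\begin{proof}
Let $W\subset F\times F$ be the smallest closed subset defined over $\overline{k_F}$ which contains $(x,y)$. By Lemma \ref{lem:fibre} it dominates both factors. Since $(x,y)$ is a generic point of $W$, the following hold for $(x',y')\in W$ near $(x,y)$: the variety $W$ is smooth, its second projection is a submersion, the dimension of $V(x',j+i)$ is constant, and $V(x',j)\subset V(y',0)$.

Choose a local holomorphic section $w\mapsto(\xi(w),w)$ of the second projection, with $\xi(y)=x$. Extend a given $s\in V(x,j+i)$ to a holomorphic family $s_w\in V(\xi(w),j+i)$, with $s_y=s$. One derivative with respect to the parameter $w$ lowers the order of vanishing at $\xi(w)$ by at most one. Therefore
$$
\partial_w^\alpha s_w\in V(\xi(w),j)\subset V(w,0)\qquad\text{for }|\alpha|\leq i .
$$
Trivialize $L$ near $y$, and consider the function $(w,z)\mapsto s_w(z)$ near $(y,y)$. All its $w$-derivatives of order at most $i$ vanish on the diagonal. So it vanishes to order greater than $i$ along the diagonal. Setting $w=y$, we get $s\in V(y,i)$.
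\end{proof}

\begin{lem}\label{lem:count}
We have $\dim H^0(F,L^{\otimes\ell})\leq(4n^2\ell)^n$.
\end{lem}

\begin{proof}
Put $\delta=(2n+1)\ell$. We show by induction that the sections in $V(x,i\delta)$ vanish on the set $Z_i$ of Lemma \ref{lem:fibre}. This is clear for $i=0$.

Assume it for $i$, and let $s\in V(x,(i+1)\delta)$. By Lemma \ref{lem:differentiation}, $s$ vanishes to order greater than $\delta$ at each $y\in Z_i\cap X^\circ$. Let $C$ be short at $y$; it is contained in $F$. If $s$ did not vanish on $C$, we would have $\ell\,L\cdot C>\delta\mult_yC$, which is false. So $s$ vanishes on $Z_{i+1}$.

Since $t\leq\dim F\leq n$, a section is determined by its jet of order $n\delta$ at $x$. Hence $\dim V\leq(n\delta+1)^n\leq(4n^2\ell)^n$.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:fibration} and Theorem \ref{theo:tower}}

Let $\mathcal K\subset k(X)$ be the subfield which corresponds to $k_{F_x}$ under the isomorphism $k(X)\simeq k(x)$. By $\Gamma$-equivariance it does not depend on $x$. It is $G$-stable, because $F_{gx}=gF_x$ has the same field of definition as $F_x$. By Lemma \ref{lem:fibre}, its transcendence degree is $n-\dim F_x<n$.

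If $g\in Q$, the embeddings $x$ and $gx$ agree on $\mathcal K$. So they are conjugate over $k_{F_x}$, and $gF_x=F_x$. Thus $Q$ acts on
$$
R=\bigoplus_{\ell\geq0}H^0(F_x,L^{\otimes\ell}),
$$
which is an integral domain. Property a) is Lemma \ref{lem:count}. Property b) holds because the sections of $L$ separate $x$ and $gx$ for $g\neq1$.

Let $\theta_x$ be the character of $R_1$. Its values are algebraic, and $\theta_{\sigma x}=\sigma\circ\theta_x$ for $\sigma\in\Gamma$. Since $\Aut(\C/\bar k)$ is transitive on $X^\circ$, the character $\theta_x$ does not depend on $x$. It is therefore fixed by $\Gamma$, and takes its values in $k$. The identity $\theta_{gx}(gqg^{-1})=\theta_x(q)$ shows that it is $G$-invariant. Proposition \ref{prop:fibration} is proved.

For Theorem \ref{theo:tower} we may take $k$ finitely generated. A rationally connected variety of positive dimension is uniruled, so the proposition applies, and we put $G_1=Q$. The field $\mathcal K$ is the function field of a variety $Y$ dominated by $X$. This variety is rationally connected, it has smaller dimension, and $G/G_1$ acts faithfully on it. We repeat the construction until the variety is a point, and we repeat the last subgroup if there are fewer than $n$ steps. \hfill$\Box$

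\medskip

Note that each factor $G_i/G_{i-1}\subset G/G_{i-1}$ comes with an algebra $R$ satisfying a), b) and c).

\section{Jordan's theorem}\label{sec:jordan}

\subsection{Groups acting on a small graded algebra}

We recall some facts about a finite group $Q$; see \cite{Is}.

$\bullet$ (Chermak--Delgado) If $Q$ has an abelian subgroup of index $j$, it has a characteristic abelian subgroup of index at most $j^2$.

$\bullet$ (Kaloujnine) A group of automorphisms of $Q$ which acts trivially on the factors of a normal series is nilpotent.

$\bullet$ Let $\Phi\subset\Phi^*$ be the Fitting and generalized Fitting subgroups of $Q$. Then $C_Q(\Phi^*)\subset\Phi^*$. The quotient $\Phi^*/\Phi$ is a product of non-abelian simple groups $S_1,\dots,S_t$, which are the central quotients of mutually commuting quasi-simple subgroups $E_1,\dots,E_t$ of $Q$.

We also use the classification of finite simple groups, the fact that they are generated by two elements, and the bounds of Landazuri and Seitz \cite{LS}. These bounds imply that a simple group $S$ of Lie type with a non-trivial complex projective representation of degree $N$ satisfies $\log|S|=O(\log^2N)$.

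Put $\nu=n\log(2n)$.

\begin{lem}\label{lem:group}
Let $Q$ be a normal subgroup of a finite group $G$, acting on an algebra $R$ as in Proposition \ref{prop:fibration}.

$\bullet$ For every abelian subgroup $A\subset Q$, the character group of $A$ is generated by $O(\nu)$ weights of $R_1$, and $[N_G(A):C_G(A)]\leq\exp O(\nu^2)$.

$\bullet$ There is a series of normal subgroups of $G$ going from $1$ to $Q$, and a subgroup of $G$ of index at most $\exp O(\nu^4)$ which acts trivially on its factors.
\end{lem}

\begin{proof}
By b), the weights of $A$ in $R_1$ generate its character group. Choose generators $\omega_1,\dots,\omega_r$ among them, each outside the group generated by the preceding ones. The $2^r$ products of distinct $\omega_i$ are then pairwise different. Since $R$ is a domain, they all occur in $R_0\oplus\cdots\oplus R_r$. If $r\geq1$, property a) gives
$$
2^r\leq(r+1)(4n^2r)^n,
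$$
so $r=O(\nu)$. By c), the group $N_G(A)$ permutes the weights of $R_1$, of which there are at most $(2n)^{2n}=e^{2\nu}$. An element fixing every $\omega_i$ centralizes $A$. This proves the first point.

A maximal abelian normal subgroup of the nilpotent group $\Phi$ is its own centralizer in $\Phi$. So its index is at most $\exp O(\nu^2)$. By Chermak--Delgado, $\Phi$ has a characteristic abelian subgroup $A$ of index at most $\exp O(\nu^2)$. The group $\Phi/A$ is generated by $\log_2|\Phi/A|$ elements or fewer, so
$$
|\Aut(\Phi/A)|\leq\exp O(\nu^4).
$$

Next, choose in each $E_i$ an element whose image in $S_i$ has order two. These elements generate an abelian group with quotient $(\Z/2)^t$. Hence $t=O(\nu)$. If $S_i$ is of Lie type, then $\log|S_i|=O(\nu^2)$, because $E_i$ acts faithfully on $R_1$. If $S_i$ is alternating of degree $d\geq8$, the centre of $E_i$ has order at most two. Then $E_i$ contains $(\Z/3)^{\lfloor d/3\rfloor}$, so $d=O(\nu)$ and again $\log|S_i|=O(\nu^2)$. Only finitely many simple groups remain. Thus $\Phi^*/\Phi$ has order at most $\exp O(\nu^3)$. As it is generated by $2t$ elements,
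$$
|\Aut(\Phi^*/\Phi)|\leq\exp O(\nu^4).
$$

Let $G'$ be the kernel of the action of $G$ on $A$, $\Phi/A$ and $\Phi^*/\Phi$. Its index is at most $\exp O(\nu^4)$. Put $Q'=Q\cap G'$. By Kaloujnine's theorem, some term of the lower central series of $Q'$ centralizes $\Phi^*$, and so lies in $\Phi^*$. Three more commutations with $Q'$ bring it to $1$. Thus $Q'$ is nilpotent and normal in $Q$, so $Q'\subset\Phi$. Since $[G',Q]\subset Q'$, the group $G'$ also acts trivially on $Q/\Phi^*$. The series $1\subset A\subset\Phi\subset\Phi^*\subset Q$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

Apply Lemma \ref{lem:group} to each factor $G_i/G_{i-1}\subset G/G_{i-1}$, and intersect the preimages in $G$ of the $n$ subgroups obtained. We get a subgroup $H$ of index at most $\exp O(n\nu^4)$ which acts trivially on all the factors of a normal series of $G$. So $H$ is nilpotent.

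Take a smooth projective model of $X$ on which $G$ acts regularly. It is a closed connected manifold of real dimension $2n$. Its Dolbeault--Dirac operator is $G$-invariant, with index $\chi(X,\mathcal O_X)=1$, because a rationally connected manifold has no non-zero holomorphic form of positive degree \cite[IV.3.8]{Ko}. By Corollary \ref{coro:nilpotent}, $H$ has an abelian subgroup of index at most $\exp O(n^4)$. By Chermak--Delgado, $G$ has a normal abelian subgroup $B$ with
$$
\log[G:B]=O\big(n^5\log^4(2n)\big)=O(n^6).
$$

Now let $k=\Q$. The order of $B$ is a product of orders of abelian subgroups $A_i\subset G_i/G_{i-1}$. The character of the corresponding space $R_1$ is rational. So a weight of $A_i$ of order $e$ occurs together with its $\varphi(e)$ Galois conjugates, and $\sqrt{e/2}\leq\varphi(e)\leq(2n)^{2n}$. The first point of Lemma \ref{lem:group} gives $\log|A_i|=O(\nu^2)$. Hence $\log|G|=O(n^6)$. \hfill$\Box$

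\begin{rem}\label{rem:cfsg}
Facts about simple groups served only to bound $\Phi^*/\Phi$. The classical theorem of Jordan, applied to $Q\subset GL(R_1)$, already bounds $[Q:\Phi]$ explicitly in terms of $n$. So the answer to Serre's question, with a larger effective constant, does not depend on the classification.
\end{rem}

\section{Pontryagin numbers}\label{sec:pontryagin}

Let $M$ be closed and oriented, of dimension $2f$. We write $\sign(M,E)$ for the index of the signature operator twisted by a virtual complex bundle $E$. If $V$ is a complex vector bundle, the class $\gamma^j(V-\rk V)$ is an integral combination of exterior powers of $V$, and its Chern character is $c_j(V)$ plus terms of higher degree. When $j_1+\cdots+j_s=f$, the index theorem \cite{ASi} gives
\begin{equation}\label{eq:chern}
\sign\Big(M,\prod_i\gamma^{j_i}(V_i-\rk V_i)\Big)=2^f\int_M\prod_ic_{j_i}(V_i).
\end{equation}

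\subsection{Proof of Theorem \ref{theo:diff}}

Take $V_i=\T_\C M$ in (\ref{eq:chern}). We obtain a symbol of non-zero index which is equivariant for every finite group of orientation preserving diffeomorphisms, and whose index does not depend on the group. Csik\'os, Pyber and Szab\'o \cite{CPS2} proved that every finite group acting effectively on a compact manifold $M$ has a nilpotent subgroup of index bounded in terms of $M$. We apply Corollary \ref{coro:nilpotent} to the orientation preserving part of that subgroup. \hfill$\Box$

\subsection{Divisibility in low dimension}

For the Monster the constant of Theorem \ref{theo:orbit} is too large. We need a statement with the exact range of dimensions.

\begin{prop}\label{prop:divisible}
Let $p$ be an odd prime. Suppose that a non-abelian finite $p$-group $P$ acts smoothly and effectively on a closed connected oriented manifold $M$ of dimension at most $2p-2$. Then all Pontryagin numbers of $M$ are divisible by $p$.
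\end{prop}

\begin{proof}
We may assume that $\dim M$ is a multiple of $4$. Choose a central element $z\in[P,P]$ of order $p$. Let $F$ be a component of $M^z$. Its normal bundle is non-zero and splits as a sum of complex bundles $N_j$, $1\leq j\leq(p-1)/2$, on which $z$ acts by $e^{2i\pi j/p}$. This orients $F$.

For a monomial $\omega$ of top degree in the Pontryagin classes, the localization formula in $\langle z\rangle$-equivariant cohomology modulo $p$ \cite{tD} is the identity
$$
\int_M\omega=\sum_F\int_F\frac{\omega(\T M|_F)}{e(\bigoplus_jN_j)}\qquad\text{in }\Fp[u,u^{-1}],
$$
where the classes on the right are equivariant and $\deg u=2$. The term of $F$ is an $\Fp$-linear combination of the Chern numbers of the bundles $\T_\C F$ and $N_j$. Components in the same $P$-orbit contribute equally. So it suffices to show that these Chern numbers are divisible by $p$ when $F$ is $P$-invariant. By (\ref{eq:chern}), it is enough to prove that $p$ divides $\sign(F,E)$ whenever $E$ is a tensor product of exterior powers of $\T_\C F$ and of the $N_j$. The element $z$ acts on such a bundle by a scalar.

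Suppose that this scalar is not $1$. The equivariant index is then a combination of irreducible representations of $P$ on which $z$ acts non-trivially. As $z\in[P,P]$, none of them has dimension one. So their dimensions are divisible by $p$.

Suppose that the scalar is $1$. Choose $N_j\neq0$, and use the Adams operations to define
$$
\phi(k)=\sign(F,E\otimes\psi^kN_j).
$$
The previous argument shows that $p$ divides $\phi(1),\dots,\phi(p-1)$. By the index theorem, $\phi$ is a polynomial of degree at most $\frac12\dim F\leq p-2$. Hence
$$
\sum_{k=0}^{p-1}(-1)^k\binom{p-1}{k}\phi(k)=0,
$$
and $p$ divides $\phi(0)=\rk N_j\cdot\sign(F,E)$. Since $1\leq\rk N_j\leq p-1$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{theo:monster}}

The Monster is simple, so the action is effective. Its Sylow $13$-subgroup is non-abelian, of order $13^3$ \cite{At}. As $24=2\cdot13-2$, Proposition \ref{prop:divisible} shows that all Pontryagin numbers of $M$ are divisible by $13$. In terms of the Chern roots $\pm x_i$ of $\T_\C M$,
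$$
\widehat A(M,\T_\C M)-24\,\widehat A(M)=\int_M\Big(\sum_{i=1}^{12}(2\cosh x_i-2)\Big)\prod_{i=1}^{12}\frac{x_i/2}{\sinh(x_i/2)} .
$$
The integral extracts the terms of degree $12$ in the $x_i$. The sum has no constant term, and up to degree $12$ its denominators divide $12!$. So the product is needed only up to degree $10$, where its denominators involve only primes at most $11$. The right hand side is therefore a combination of Pontryagin numbers with $13$-integral coefficients. \hfill$\Box$

\section{Examples}\label{sec:examples}

\subsection{The constants cannot be small}

Let $W$ be the group of signed permutations of $n$ letters, and let $\ell>|W|$ be a prime. The group $(\Z/\ell)^n\rtimes W$ acts faithfully on $(\C^*)^n$. An abelian subgroup of index less than $\ell$ contains $(\Z/\ell)^n$, which is its own centralizer. So the index in Theorem \ref{theo:main} can be as large as $2^nn!$.

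On an elliptic curve, the Dolbeault operator twisted by a line bundle of degree $p^v$ has index $p^v$. It is preserved by a finite Heisenberg $p$-group all of whose orbits have $p^{2v}$ points. So the coefficient of $v$ in Theorem \ref{theo:orbit} cannot be $1$. The group $(\Z/p)^2$ acts without fixed point on $\Pbb^{p-1}$, whose Todd genus is $1$. So the term $c_p(m)$ cannot be removed.

\subsection{The hypotheses are needed}

If $E$ is an elliptic curve, then $\Bir(E\times\Pbb^1)$ contains Heisenberg groups of order $p^3$ for all $p$ \cite{Za}. Proposition \ref{prop:fibration} applies to this surface, but its Todd genus is $0$. Thus the index cannot be dispensed with in the last step of the proof of Theorem \ref{theo:main}.

The Heisenberg group of order $p^3$ acts effectively on $\Pbb(\C^p\oplus\C^2)$. This manifold has real dimension $2p+2$, the next multiple of $4$ after $2p-2$, and it has the Pontryagin number $(p+2)^{(p+1)/2}$. So the range in Proposition \ref{prop:divisible} is optimal.

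Connectedness is needed in Theorem \ref{theo:monster}, since a free orbit of spheres can be added to any manifold. We do not decide whether the moonshine module is the equivariant Witten genus of a disconnected manifold.

\subsection{Essential dimension}

The essential dimension $\mathrm{ed}_k(G)$ is the least dimension of a faithful $G$-variety over $k$ which is equivariantly dominated by a linear representation. Such a variety is rationally connected. Reichstein \cite{Re} deduced from Birkar's theorem that essential dimension is unbounded in various families of groups. Theorem \ref{theo:tower} supplies a rate.

Let $p\geq5$. The simple group $PSL_2(\Fp)$ has no faithful complex representation of dimension less than $(p-1)/2$. A faithful representation of $\Z/p$ with rational character has dimension at least $p-1$. So both $n=\mathrm{ed}_\C(PSL_2(\Fp))$ and $n=\mathrm{ed}_\Q(\Z/p)$ satisfy $(2n)^{2n}\geq(p-1)/2$. In particular
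$$
n\geq\Big(\frac12+o(1)\Big)\frac{\log p}{\log\log p}\qquad\text{as }p\to\infty .
$$

\end{document}
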